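# Diffeomorphisms with prescribed Lyapunov exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every compact connected manifold of dimension $d\ge 2$, every nonzero list of $d$ real numbers with zero sum is the Lyapunov spectrum of an ergodic, volume-preserving $C^\infty$ diffeomorphism. Repeated and vanishing entries are allowed. The zero list being classical, this proves the general weak flexibility conjecture of Bochi, Katok and Rodriguez Hertz.

## Introduction

Lyapunov exponents are the first numerical invariants one attaches to a smooth ergodic system. Let $M$ be a compact connected manifold of dimension $d\ge2$, possibly with boundary, and let $m$ be a smooth probability volume on $M$. We write $\mathrm{Diff}^\infty_m(M)$ for the group of $C^\infty$ diffeomorphisms preserving $m$. If $f\in \mathrm{Diff}^\infty_m(M)$ is ergodic, the limits
$$\lambda_i(f)=\lim_{n\to\infty}\frac1n\log\big(i\text{-th singular value of }Df^n(x)\big)$$
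exist and are constant almost everywhere. The list $\lambda_1(f)\ge\dots\ge\lambda_d(f)$ is the *Lyapunov spectrum* of $f$. Conservation of volume forces its sum to vanish.

Is there any other constraint? A series of constructions suggests that the topology of $M$ imposes none. Anosov and Katok [AK] and Anosov [An] produced ergodic diffeomorphisms with all exponents zero. Katok [K] built Bernoulli diffeomorphisms on all surfaces, and Brin, Feldman and Katok [BFK] did so in higher dimension. Dolgopyat and Pesin [DP] obtained Bernoulli diffeomorphisms without zero exponents on every manifold. These works do not prescribe the values of the nonzero exponents. Doing so is the first problem in the flexibility program of Bochi, Katok and Rodriguez Hertz.

**Conjecture** (weak flexibility, [BKR, Conjecture 1.1]). *Every list $\xi_1\ge\dots\ge\xi_d$ with zero sum is the Lyapunov spectrum of an ergodic $f\in\mathrm{Diff}^\infty_m(M)$.*

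The same authors proved the following case by deforming linear Anosov maps.

**Theorem** (Bochi–Katok–Rodriguez Hertz). *The conjecture holds when $M=\mathbb T^d$ and the $\xi_i$ are distinct.*

Carrasco and Saghin [CS] later enlarged the range of exponents attained in certain homotopy classes on tori. The general case presents two further difficulties. There is no Anosov map to start from, and the method of [BKR] degenerates when two exponents meet (see [BKR, §1.7.1]).

The zero list is recorded as known in [BKR, §1.2], on the basis of [AK, An], and we add nothing to that case. We prove the conjecture for all other lists.

**Theorem A.** *Every nonzero list $\xi_1\ge\dots\ge\xi_d$ with zero sum is the Lyapunov spectrum of an ergodic $f\in\mathrm{Diff}^\infty_m(M)$.*

For instance, $S^3$ carries an ergodic diffeomorphism with spectrum $(1,1,-2)$. The construction gives more. Recall that a *K-automorphism* is a measure-preserving automorphism with trivial Pinsker $\sigma$-algebra. It is mixing, and its positive powers are again K-automorphisms.

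**Theorem B.** *The diffeomorphism in Theorem A can be chosen to be a K-automorphism, infinitely tangent to the identity along $\partial M$.*

Two consequences are proved in Section 4.

**Corollary 1.** *If no $\xi_i$ vanishes, $f$ can be chosen Bernoulli. In particular, for every $1\le u\le d-1$ and $h>0$, the manifold $M$ carries a nonuniformly hyperbolic Bernoulli diffeomorphism with unstable dimension $u$ and entropy $h$.*

The strong flexibility conjecture [BKR, Conjecture 1.2] asks for $f$ in a prescribed connected component of $\mathrm{Diff}^\infty_m(M)$.

**Corollary 2.** *The diffeomorphism in Theorem B can be chosen in the identity component of $\mathrm{Diff}^\infty_m(M)$. Hence strong flexibility holds for that component when $d\ge3$.*

### Discussion and questions

Our maps are the identity outside an open subset of $M$ diffeomorphic to a domain of $\mathbb R^d$. They do not reach general isotopy classes, and there strong flexibility remains open.

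**Question 1.** Is every nonzero list with zero sum realized in the isotopy class of a hyperbolic automorphism of $\mathbb T^3$?

Our maps are not Anosov either, so the Anosov version [BKR, Conjecture 1.4] is not addressed. When some exponent vanishes, we obtain only the K-property.

**Question 2.** Is every nonzero list with zero sum realized by a Bernoulli diffeomorphism?

## 1. The main technique: lowering exponents along a foliation

Shub and Wilkinson [SW], and then Baraviera and Bonatti [BB], showed that a conservative perturbation mixing two invariant directions moves their averaged exponents toward each other. Avila, Crovisier and Wilkinson [ACW] localized this argument to orbit segments. In their scheme, Jensen's inequality gives an elementary perturbation a definite effect. Independent copies along a segment of length $n$ give an effect proportional to $n$, and a Rokhlin tower treats most orbits at once. Towers of such perturbations also underlie [BKR]. There it is observed that perturbing inside a smooth invariant foliation leaves the transverse exponent unchanged.

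We follow the scheme of [ACW], but we do not need the perturbation to be $C^1$-small. This allows us to replace the $n$ small perturbations by one large one, whose Jensen defect uses up almost all the hyperbolicity of the segment. It stops just short of the exchange of directions in the Mañé–Bochi argument [Bo].

Let $X$ be a manifold without boundary, not necessarily compact, with a smooth probability volume $m$. Let $\mathcal F$ be a smooth foliation of $X$ by surfaces, with a continuous metric on $T\mathcal F$. For a smooth diffeomorphism $f$ preserving $m$ and $\mathcal F$, write $Tf=Df|T\mathcal F$. If $Tf^{\pm1}$ are bounded, the cocycle $Tf$ has two Lyapunov exponents almost everywhere. We call their integrals $\mu_+(f)\ge\mu_-(f)$ the *leaf exponents*.

**Definition.** Such a map $f$, with $Tf^{\pm1}$ bounded, is *monotone* if there is a continuous field $Q$ of quadratic forms of signature $(1,1)$ on $T\mathcal F$ such that
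$$Q(Tf\,v)>Q(v)\qquad\text{for all } v\ne0 .$$

This is a leafwise version of the conditions of Lewowicz [Le], Wojtkowski [W] and Katok–Burns [KB]. No uniformity is required at infinity. We will see that it implies $\mu_+>0>\mu_-$, so the range of $\sigma$ below is optimal. A *box* is the image of a closed Euclidean ball under a foliation chart.

**Theorem C.** *Let $f$ be monotone and ergodic, and let $0<\sigma<\min(\mu_+(f),-\mu_-(f))$. There is a smooth volume-preserving isotopy from the identity to a map $\Psi$, supported in finitely many disjoint boxes and preserving each of their plaques, such that $g=f\circ\Psi$ is monotone and*
$$\mu_+(g)=\mu_+(f)-\sigma,\qquad \mu_-(g)=\mu_-(f)+\sigma .$$

To use this, we construct a foliation by surfaces on an open subset of full measure in $M$. Its holonomy acts diagonally on the normal bundle. The $d-2$ transverse exponents are then homomorphisms on a group of leaf-preserving maps, so they can be prescribed exactly, with any multiplicities. Monotone maps in this group turn out to be K-automorphisms.

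A small perturbation of an explicit monotone map has transverse exponents $\xi_2/N,\dots,\xi_{d-1}/N$, with $N$ large. Theorem C brings its leaf exponents to $\xi_1/N$ and $\xi_d/N$. The $N$-th power of the resulting map has the required spectrum.

## 2. Realization of a Lyapunov spectrum

Here we deduce Theorem B, and hence Theorem A, from Theorem C.

### 2.1. Monotone maps

Let $f$ be monotone for $Q$, and let $x\in X$ and $n\ge1$. The form $(Tf^n)^*Q-Q$ at $x$ is positive definite, so it can be diagonalized together with $Q$. Since $(Tf^n)^*Q$ has signature $(1,1)$, we obtain frames $E:\mathbb R^2\to T_x\mathcal F$ and $E':\mathbb R^2\to T_{f^nx}\mathcal F$, in both of which $Q$ reads $u^2-v^2$, such that
$$Tf^n(x)\,E=E'\,\mathrm{diag}\big(e^{a_n(x)},e^{-b_n(x)}\big),\qquad a_n(x),\,b_n(x)>0. \tag{1}$$
The numbers $e^{2a_n}$ and $e^{-2b_n}$ are the eigenvalues of $(Tf^n)^*Q$ relative to $Q$, so they vary continuously. Moreover
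$$e^{2a_n}=\min\{Q(Tf^nv):Q(v)=1\},$$
which gives $a_{n+l}\ge a_n+a_l\circ f^n$. The same inequality holds for $b_n$, by considering $f^{-1}$ and $-Q$. The next lemma is in the spirit of [W].

**Lemma 2.1.**

1. *There is a continuous $C:X\to[1,\infty)$, independent of $n$, with $\|E^{\pm1}\|\le C(x)$ and $\|E'^{\pm1}\|\le C(f^nx)$.*
2. *The functions $a_n/n$ and $-b_n/n$ converge in measure to the two exponents of $Tf$. Almost everywhere, one exponent is positive and the other negative.*
3. *Let $f_s$ be monotone for $Q_s$. Suppose that $f_s$, $Tf_s$ and $Q_s$ are continuous in $(s,x)$, and that $Tf_s^{\pm1}$ are uniformly bounded. Then $\mu_+(f_s)$ is continuous in $s$.*

*Proof.* Let $e$ be the second vector of $E$. Then $Q(e)=-1$ and $Q(Tf\,e)\le Q(Tf^ne)<0$. So the positive definite form $(Tf)^*Q-Q$ is less than $1$ on $e$. This bounds $e$ locally uniformly in $x$. It also bounds $E^{\pm 1}$, because $e$ and $Q$ determine the other vector up to sign. The same argument with $f^{-1}$ applies to the first vector of $E'$. This proves the first item.

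Consequently $\log\|Tf^n(x)\|$ differs from $a_n(x)$ by at most $\log (C(x)C(f^nx))$, and $\log\|Tf^n(x)^{-1}\|$ differs from $b_n(x)$ by at most the same amount. Convergence in measure follows from the invariance of $m$. By superadditivity, the top exponent is at least the Birkhoff average of $a_n/n$ under $f^n$, which is positive. The bottom exponent is treated in the same way.

This lower bound, Fatou's lemma and subadditivity give
$$\sup_n\frac1n\int a_n\,dm=\mu_+(f)=\inf_n\frac1n\int\log\|Tf^n\|\,dm .$$
In a family as in the third item, the left side is lower semicontinuous and the right side is upper semicontinuous. ∎

### 2.2. A foliated model

Put $k=d-2$. When $k=0$, the fibers and parameters below are absent and there is a single leaf.

**2.2.1. The base.** Let $P$ be the quotient of $\mathbb R^2\setminus\mathbb Z^2$ by the maps $z\mapsto\pm z+l$, $l\in2\mathbb Z^2$. It is a sphere with four punctures, called *corners*, made of two unit squares glued along their *edges*. Euclidean area and the quadratic form $Q_0(v)=v_xv_y$ descend to $P$. We also fix a complete metric on $P$ that equals $|dz|/|z-z_0|$ near each corner $z_0$.

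**2.2.2. The foliation.** Identify $\mathbb T=\mathbb R/\mathbb Z$ with the boundary of the Poincaré disc, and let $t\in[0,1]^k$. Let $A_j$ be the rotation of angle $2\pi/3$ about $0$. Let $B_j$ be the hyperbolic rotation of the same angle about $\tanh(t_j/2)$. The product maps $A=(A_j)$ and $B=(B_j)$ act on $\mathbb T^k$, and $A^3=B^3=\mathrm{id}$.

Up to sign, $B_jA_j$ has trace $(1-3\cosh t_j)/2\in(-2,-1]$. It is therefore elliptic, and its rotation number $\alpha_j$ is strictly monotone in $t_j$. Call $t$ *good* if all $t_j>0$ and the vector $\alpha=(\alpha_j)$ is Diophantine. Good parameters accumulate at $0$.

Take the product of each square with $\mathbb T^k$. Glue the first product to the second by the identity over the left and bottom edges, by $A$ over the right edge, and by $B^{-1}$ over the top edge. This gives a torus bundle $X_t\to P$, with a foliation $\mathcal F_t$ whose leaves are locally the sets $\{\theta=\mathrm{const}\}$.

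The trivializations obtained from those of the squares by continuation along paths are called *parallel*. Their transition maps lie in the group $\langle A,B\rangle$. Up to inversion and conjugacy, the holonomies around the corners are $\mathrm{id}$, $A$, $B$ and $BA$.

Each leaf covers $P$, and we give it the lifted complete metric. The leaves then have uniformly bounded geometry. We also lift $Q_0$ to $T\mathcal F_t$.

**2.2.3. The volume.** An elliptic map preserves the visual probability measure seen from its fixed point. For the identity we use Lebesgue measure. So over the open star of each corner, the $j$-th circle factor carries a holonomy-invariant length form of total length $1$. Patch these four forms with a fixed partition of unity on the sphere.

We obtain fiberwise length forms $\nu_j$ of total length $1$, smooth in $t$. In a parallel trivialization, $\nu_j=J_j(q,\theta_j)\,d\theta_j$. The function $J_j$ is locally independent of $q$ near the corners, and $J_j\equiv1$ when $t=0$. The formula
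$$\eta_j=d_q\log J_j$$
defines a closed $1$-form along the leaves, with compact support in $X_t$. Holonomy along a leafwise path multiplies $\nu_j$-length by $\exp\int\eta_j$.

Give $X_t$ the product of normalized area and $\nu_1\cdots\nu_k$. Rotation by $\nu_j$-arclength makes the union of the $X_t$ a principal $\mathbb T^k$-bundle over $P\times[0,1]^k$. This bundle is trivial, since $P$ retracts to a graph. We therefore identify every $X_t$ with
$$X=P\times\mathbb T^k$$
with its product volume. Only the foliation depends on $t$, and it does so smoothly. The holonomies of $\mathcal F_0$ are translations.

**2.2.4. The embedding.** We use two results.

- (Greene–Shiohama [GS].) Two smooth volumes of the same finite mass on a connected open subset of $\mathbb R^d$ differ by a diffeomorphism.
- (Schlenk [Sc].) An open subset of $\mathbb R^d$ has a smooth volume-preserving embedding into every connected oriented $d$-manifold of equal or larger volume.

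By the first, we may identify $P$, preserving normalized area, with an open disc $D$ minus three points. The torus $\mathbb T^k$ embeds in $\mathbb R^{k+1}$ as a two-sided hypersurface, so $D\times\mathbb T^k$ is diffeomorphic to a bounded domain of $\mathbb R^d$. The interior of $M$ contains a connected orientable open set of full measure: join the top simplices of a triangulation along a spanning tree of the dual graph.

The two results now give volume-preserving open inclusions
$$X\subset D\times\mathbb T^k\subset \operatorname{int}M,\qquad m(X)=1,$$
which we fix once and for all.

### 2.3. Transverse exponents

Let $\mathcal G_t$ be the group of those $f\in\mathrm{Diff}^\infty_m(M)$ that are infinitely tangent to the identity on $M\setminus X$ and satisfy the following on $X$.

- **(G1)** In parallel trivializations, $f$ is locally of the form $(q,\theta)\mapsto(F(q,\theta),h\theta)$ with $h\in\langle A,B\rangle$.
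- **(G2)** The leafwise derivatives of $f^{\pm1}$ of each order are bounded in the leaf metric.
- **(G3)** The functions $\tau_j(f)=\log\big(h_j'\cdot (J_j\circ f)/J_j\big)$ are bounded.

The normal bundle of $\mathcal F_t$ is a sum of $k$ lines normed by the $\nu_j$. By (G1), $Df$ acts on it by $\mathrm{diag}(e^{\tau_j(f)})$. Since $\tau_j(f\circ g)=\tau_j(f)\circ g+\tau_j(g)$, the maps
$$\chi_j(f)=\int\tau_j(f)\,dm$$
are homomorphisms $\mathcal G_t\to\mathbb R$.

**Lemma 2.2.** *If $f\in\mathcal G_t$ is ergodic, its Lyapunov exponents, with multiplicity, are $\mu_+(f),\mu_-(f),\chi_1(f),\dots,\chi_k(f)$.*

*Proof.* The spectrum is the union of the spectra on the invariant subbundle $T\mathcal F_t$ and on the quotient, for the norms induced from $M$. Exponents are limits in measure, so a measurable change of norms between two bounded cocycles does not affect them. We may thus use the leaf metric and the $\nu_j$. Birkhoff's theorem computes the quotient exponents. ∎

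Transverse exponents on projective circle bundles are studied in [AY]. For the relation between incompressible fields tangent to a foliation and the Reeb class, represented here by $\sum\eta_j$, see [Mi].

**Lemma 2.3.** *If $t$ is good and $c\in\mathbb R^k$, there is a compactly supported, divergence-free vector field $Z$ on $X$, tangent to $\mathcal F_t$, whose flow satisfies $\varphi^s\in\mathcal G_t$ and $\chi_j(\varphi^s)=sc_j$.*

*Proof.* The flow of any such field lies in $\mathcal G_t$, and $\tau_j(\varphi^s)=\int_0^s\eta_j(Z)\circ\varphi^r\,dr$. So we must arrange that $\int\eta_j(Z)\,dm=c_j$.

Choose a small closed disc $\Delta\subset P$ near the corner with holonomy $BA$. Over $\Delta$, reparametrize the circles of a parallel trivialization so that $\nu_j=d\theta_j$. Let $\beta(q)$ be smooth and supported in $\Delta$, with $\int\beta\,dm=1$.

Let $\gamma$ be a loop based in $\Delta$, with holonomy $h$, and let $u\in C^\infty(\mathbb T^k)$. Take a compactly supported isotopy of $P$ that drags $\Delta$ along $\gamma$ and ends with the identity on $\Delta$. Lift it along the leaves to an isotopy $I_s$ of $X$, with velocity field $W_s$. Define $w_s$ by $w_s\,m=(I_s)_*(\beta u\,m)$, and put
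$$Z_{\gamma,u}=\int_0^1w_sW_s\,ds .$$
The continuity equation $\partial_sw_s=-\operatorname{div}(w_sW_s)$ and the definition of $\eta_j$ give
$$\operatorname{div}Z_{\gamma,u}=\beta\,(u-h_*u),\qquad \int\eta_j(Z_{\gamma,u})\,dm=\int_{\mathbb T^k}u\,\log h_j'\,d\theta, \tag{2}$$
where $h_*u$ is the push-forward of $u$ as a density.

Choose $\gamma$ with holonomy $A$. As $t_j>0$, the fixed point of $B_jA_j$ is not $0$, so $A_j$ does not preserve its visual measure. In the present coordinates, the functions $\log h_j'(\theta_j)$ are therefore nonconstant. They depend on different variables, so they are linearly independent. Choose $u$ for which the integrals in (2) equal the $c_j$.

A loop $\gamma_0$ around the corner has holonomy $h_0(\theta)=\theta+\alpha$. Since $\alpha$ is Diophantine and $u-h_*u$ has zero mean, Fourier series give a smooth $v$ with $v-(h_0)_*v=h_*u-u$. By (2), the field $Z=Z_{\gamma,u}+Z_{\gamma_0,v}$ has the required properties. ∎

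### 2.4. An initial monotone map

We use linked twists, as in Burton–Easton [BE]. We extend them to $M$ by making them very flat at the corners, as in Katok [K].

**Proposition 2.4.** *There are maps $K_t\in\mathcal G_t$, continuous in $t$ for the $C^\infty$ topology on $M$, such that all $\chi_j(K_t)$ vanish and $K_t$ is monotone for $Q_0$ when $t$ is small.*

*Proof.* Call *profile* a smooth map $\phi:[0,1]\to[0,1]$ with the following properties:

- it fixes both endpoints, and all its derivatives vanish there;
- $\phi'>0$ on $(0,1)$, and $\phi(1-\phi)/\phi'$ is bounded.

The square $\phi^2=\phi\cdot\phi$ of a profile is a profile.

*The twists.* The strip $(\mathbb R\times[0,1])\setminus\mathbb Z^2$ is simply connected, so the bundle pulled back to it has a parallel trivialization. Let $J(x,y,\theta)=\prod_jJ_j$ there. This function extends smoothly to the integer points, being independent of $(x,y)$ near them. It is $6$-periodic in $x$, because $A^3=\mathrm{id}$. Define $H_\phi(x,y,\theta)=(x',y,\theta)$ by
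$$\int_x^{x'}J(r,y,\theta)\,dr=\phi(y)\int_0^6J(r,y,\theta)\,dr. \tag{3}$$
This map preserves the volume and commutes with the deck transformations. It is infinitely tangent to the identity along $y=0$. Along $y=1$ it is infinitely tangent to the translation by $6$, which induces the identity on $X$. Hence it defines a diffeomorphism of $X$ satisfying (G1).

Near an integer point with $y=0$, respectively $y=1$, equation (3) reads
$$x'=x+\phi(y)\,w(y,\theta),\qquad\text{respectively}\qquad x'=x+6-(1-\phi(y))\,w(y,\theta). \tag{4}$$
Here $w$ is smooth and positive, and $w\to6$ in $C^1$ as $t\to0$. Modulo the translation by $6$, these maps and their inverses fix the integer point and have bounded derivatives. The bounds persist under dilation about that point, which gives (G2).

The functions $\log J_j$ are bounded on the strip, so $\tau_j(H_\phi^n)$ is bounded independently of $n$. This gives (G3) and $\chi_j(H_\phi)=0$.

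Exchanging $x$ and $y$, and using $B^3=\mathrm{id}$, we define vertical twists $V_\phi$ with the same properties.

*Extension to $M$.* For large $i$, let $N_i\subset X$ be the compact set lying over the points whose Euclidean distance to the corners is in $[2^{-i-1},2^{-i}]$.

Given any numbers $\varepsilon_i>0$, there is a profile with $\phi(1-y)=1-\phi(y)$ and $\|\phi\|_{C^i[0,2^{-i}]}\le\varepsilon_i$ for all large $i$. Indeed, near $0$ take for $\phi''$ a sum of nonnegative dyadic bump functions with rapidly decreasing positive coefficients. Convexity then gives $\phi\le\phi'$ near $0$.

By (3), given any $\delta_i>0$, we can choose the $\varepsilon_i$ so that the twists with profiles $\phi$ and $\phi^2$ are $\delta_i$-close to the identity in $C^i(N_i)$, for all $t$. Here derivatives are measured in $M$. Take $\delta_i=o(\operatorname{dist}(N_i,M\setminus X))$. Every derivative of the difference between a twist and the identity is then $o(\operatorname{dist}(\cdot,M\setminus X))$. So the twists extend by the identity to elements of $\mathcal G_t$, continuously in $t$. We remain free to decrease the $\delta_i$, and will use this in Section 4.2. Set
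$$K_t=V_\phi\, H_\phi\, V_{\phi^2}\,H_{\phi^2}\,V_\phi\, H_\phi .$$

*Monotonicity for $t=0$.* A horizontal twist with profile $\psi$ covers the shear $(x,y)\mapsto(x+6\psi(y),y)$. It increases $Q_0(v)$ by $6\psi'(y)v_y^2$, and it leaves $v$ unchanged when this increment is zero. Vertical twists behave symmetrically.

Follow a point through the six factors. Call a horizontal factor *active* if it is applied off the horizontal edges, and similarly for vertical factors. An inactive factor fixes the point. If one factor of each kind is active, a vector with zero total increment has $v_x=v_y=0$, which is what we want.

Suppose that no vertical factor is active. Then the last two horizontal factors carry a point on a vertical edge to another such point, at the same height $y\in(0,1)$. So $6\phi(y)^2$ and $6\phi(y)$ are both integers. This is impossible, since $i^2/6\notin\mathbb Z$ for $1\le i\le5$. If no horizontal factor is active, the first two vertical factors give the same contradiction.

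*Monotonicity for small $t$.* Choose a neighborhood of the corners, independent of $t$, for whose points all six factors are given by (4) or its vertical analogue, with small displacement. Since $w\to6$ in $C^1$, the last condition on profiles shows that $\partial x'/\partial y>0$ in (4) off the horizontal edges, once $t$ is small. So the factors are again nonnegative shears, positive when active. A horizontal factor moves a point of a vertical edge by a small nonzero amount, hence off the vertical edges, and symmetrically. Thus one factor of each kind is active, and $K_t$ strictly increases $Q_0$ over this neighborhood.

The rest of $X$ is relatively compact. There the strict inequality for $t=0$ persists for small $t$. ∎

### 2.5. Ergodicity

**Proposition 2.5.** *If $t$ is good, every monotone $f\in\mathcal G_t$ is a K-automorphism.*

The proof is a Hopf argument inside the leaves. We first collect the Pesin theory it needs.

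By (G2), the maps induced by $f$ in leafwise exponential charts form a cocycle of local maps over $(X,m)$ with bounded derivatives. Its exponents are nonzero, by Lemma 2.1. We apply the stable manifold theorem for such cocycles ([R, §5]; see also [BP]). For $x$ in an invariant set $R$ of full measure, the points of its leaf whose forward orbits approach that of $x$ exponentially fast form an injectively immersed smooth line $W^s(x)$. This line depends measurably on $x$, and its tangent vectors are exponentially contracted. The lines $W^u(x)$ are defined with $f^{-1}$.

The Oseledets–Pesin reduction [KM] also gives Lyapunov charts along the orbit of $x\in R$, for arbitrarily small $\varepsilon>0$. At time $j\ge0$ the chart has size at least $\mathrm{const}\cdot e^{-\varepsilon j}$ and distorts distances by $O(e^{\varepsilon j})$. In these charts, $f$ is $\varepsilon$-close in $C^1$ to the diagonal map given by the exponents, and its second derivative is $O(e^{\varepsilon j})$.

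Absolute continuity is usually stated on compact manifolds, so we recall its short proof for curves.

**Lemma 2.6.** *Let $\gamma,\gamma'$ be smooth curves in a leaf, and let $h$ be a continuous map from a subset of $\gamma$ to $\gamma'$. Suppose that $p$ and $h(p)$ always lie on a common line $W^s(x)$, $x\in R$, which is transverse there to $\gamma$ and $\gamma'$. Then $h$ sends sets of zero length to sets of zero length.*

*Proof.* Split the domain into countably many pieces, on each of which $d(f^np,f^nhp)\le Ce^{-\beta n}$ for fixed $C,\beta>0$. It suffices to show that the restriction of $h$ to a piece is Lipschitz at each point $p$.

Use charts along the orbit of the corresponding $x$, with $\varepsilon$ much smaller than $\beta$ and than the moduli of the exponents. After finitely many iterates, both curves are nearly horizontal near $p$ and $hp$. For $\tilde p$ close to $p$ in the piece, iterate the arcs $[p,\tilde p]$ and $[hp,h\tilde p]$ until the first time $n$ at which one has chart length at least $e^{-3\varepsilon n}$. This time tends to infinity as $\tilde p\to p$, and until then both arcs stay in the charts.

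At time $j\le n$, the union of the arcs has diameter $O(e^{-3\varepsilon j})$. Slopes are contracted by the dynamics, so all slopes on the two arcs differ by $O(e^{-2\varepsilon j})$. The same holds for the logarithmic expansion rates. These errors are summable, so the ratio of the two lengths changes by a bounded factor.

At time $n$, corresponding endpoints are $O(e^{(\varepsilon-\beta)n})=o(e^{-3\varepsilon n})$ apart. The ratio of the lengths is therefore bounded at time $n$, and hence at time $0$. ∎

*Proof of Proposition 2.5.* Let $f$ be monotone for $Q$.

*The curves lie in cones.* Almost every $x$ returns infinitely often to some compact subset of $X$. If $v\neq0$ is tangent to $W^s(x)$, the increasing sequence $Q(Tf^nv)$ tends to $0$ along these returns. So $W^s(x)$ is tangent to the cone field $\{v:Q(Tf\,v)\le0\}$. Likewise $W^u(x)$ is tangent to $\{v:Q(Tf^{-1}v)\ge0\}$. These closed cone fields are continuous. Away from zero, $Q$ is negative on the first and positive on the second.

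*The curves are long.* Let $\ell(x)\in(0,\infty]$ be the smaller of the lengths $\int\sqrt Q$ of the two halves of $W^u(x)\setminus\{x\}$. Monotonicity gives $\ell(fx)\ge\ell(x)$, with strict inequality when $\ell(x)<\infty$. Since $m$ is finite and invariant, $\ell=\infty$ almost everywhere. The same holds for $W^s$, with $\sqrt{-Q}$.

Around any point of $X$, take a foliation chart whose plaques are small squares and in which $Q=dx^2-dy^2$ at the center. For some $\lambda<1$, the unstable cones lie in $\{|dy|\le\lambda|dx|\}$ and the stable cones lie in $\{|dx|\le\lambda|dy|\}$. A curve of infinite length tangent to one of these cones must leave the square.

Hence there is a smaller neighborhood $U$ of the center in which almost every point has stable and unstable graphs crossing its whole plaque. In a given plaque, each such stable graph meets each such unstable graph transversally. Holonomies along these graphs are monotone maps, so they are continuous off a countable set, and Lemma 2.6 applies to them.

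*The Hopf argument.* Let $Y$ belong to the Pinsker $\sigma$-algebra. By Ledrappier–Young [LY, Theorem B], $Y$ agrees mod $0$ with a measurable union $Y^s$ of Pesin stable manifolds of $f:M\to M$. It also agrees mod $0$ with a union $Y^u$ of unstable manifolds. If $\partial M\neq\emptyset$, we first extend $f$ by the identity to the double of $M$.

For almost every $x$, the curve $W^s(x)$ lies in the stable manifold of $x$ in $M$. Indeed, $x$ returns to a compact subset of $X$ at times $n_i$ with $n_{i+1}/n_i\to1$. At these times the leaf distance controls the distance in $M$, and between them we use the Lipschitz constant of $f$ on $M$. The same holds for $W^u(x)$.

In almost every plaque, $Y^s\triangle Y^u$ has zero area. By Lemma 2.6 for $f^{-1}$ and Fubini's theorem, we can choose a typical $x\in U$ in that plaque whose unstable graph meets $Y^s\triangle Y^u$ in zero length. By Lemma 2.6 for $f$, the stable graph of almost every $x'\in U$ in the plaque meets that unstable graph at a point $z\notin Y^s\triangle Y^u$. Then
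$$x'\in Y^s\iff z\in Y^s\iff z\in Y^u\iff x\in Y^u .$$

So the indicator of $Y$ is locally, mod $0$, a function of $\theta$ alone. It is therefore invariant under holonomy. One holonomy is conjugate to the ergodic translation by $\alpha$, so $m(Y)\in\{0,1\}$. ∎

### 2.6. Proof of Theorem B

Since the list is nonzero and has zero sum, $\xi_1>0>\xi_d$. Fix a good parameter $t$ so small that $K_t$ is monotone for $Q_0$. Let $\varphi^s$ be the flow given by Lemma 2.3 for $c=(\xi_2,\dots,\xi_{d-1})$.

This flow has compact support, so $f_N=K_t\circ\varphi^{1/N}$ is monotone for $Q_0$ when the integer $N$ is large. By Lemma 2.1, $\mu_+(f_N)\to\mu_+(K_t)>0$. Fix a large $N$ with $\mu_+(f_N)>\xi_1/N$.

The map $f_N$ is ergodic by Proposition 2.5, and $\chi_j(f_N)=\xi_{j+1}/N$. Its exponents have zero sum, so Lemma 2.2 gives $\mu_+(f_N)+\mu_-(f_N)=(\xi_1+\xi_d)/N$. The number
$$\sigma=\mu_+(f_N)-\xi_1/N=-\mu_-(f_N)+\xi_d/N$$
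therefore lies in the range allowed by Theorem C. We obtain a monotone map $g=f_N\circ\Psi\in\mathcal G_t$ with leaf exponents $\xi_1/N$ and $\xi_d/N$.

In each box, $\eta_j$ has a smooth primitive $u$ along the plaques, and $\tau_j(\Psi)=u\circ\Psi-u$. Hence $\chi_j(\Psi)=0$ and $\chi_j(g)=\xi_{j+1}/N$.

By Proposition 2.5 and Lemma 2.2, $g$ is a K-automorphism with spectrum $(\xi_1/N,\dots,\xi_d/N)$. The diffeomorphism $f=g^N$ proves Theorem B. ∎

## 3. Local perturbations of leaf exponents

We now prove Theorem C, in the general setting of Section 1. From Section 2 we use only (1) and Lemma 2.1. As in [ACW], we pass from a model perturbation to one orbit segment, and then to a tower.

### 3.1. Infinitesimal

For $c>0$, say that a linear map $L:(u,v)\mapsto(u',v')$ has *type $c$* if it is given by
$$u=\rho u'+pv,\qquad v'=qu'+\rho v,\qquad\text{with } \rho>0\ \text{ and }\ \rho,|p|,|q|\le2e^c .$$
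We write $\rho=\rho(L)$. Such a map can be absorbed by hyperbolicity only slightly larger than $c$.

**Lemma 3.1.** *Let $L$ have type $c$, and let $\Lambda=\mathrm{diag}(e^{a/2},e^{-b/2})$ with $a,b\ge c+2$. Then $\Lambda L\Lambda$ strictly increases $u^2-v^2$ on nonzero vectors, and $\|\Lambda L\Lambda\|\le3e^a/\rho(L)$.*

*Proof.* The relation $(u',v')=\Lambda L\Lambda(u,v)$ reads
$$u=\rho e^{-a}u'+pe^{-(a+b)/2}v,\qquad v'=qe^{-(a+b)/2}u'+\rho e^{-b}v .$$
All four coefficients have modulus at most $2e^{-2}<1/2$. If $(u,v)\ne0$, then $(u',v)\neq0$, and so $u^2+v'^2<u'^2+v^2$. This is the first claim.

For the second, use $|u'|\le e^a\rho^{-1}(|u|+|v|)$, together with $|v'|\le(|u'|+|v|)/2$ and $e^a/\rho>1$. ∎

Let $\mathbb B$ be the closed unit ball of $\mathbb R^2\times\mathbb R^{\dim X-2}$. We use coordinates $(x,y,\theta)$ and the foliation by planes $\{\theta=\mathrm{const}\}$.

**Lemma 3.2** (elementary perturbation). *For every $c>0$ there is a smooth isotopy $(\psi_s)_{s\in[0,1]}$ with $\psi_0=\mathrm{id}$, supported in the interior of $\mathbb B$ and preserving $\theta$ and volume, such that every $T\psi_s(z)$ has type $c$ and*
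$$\frac1{|\mathbb B|}\int_{\mathbb B}\log\rho(T\psi_1(z))\,dz>c-1 .$$

*Proof.* Convolve $e^c\mathbf 1_{[0,e^{-c}]}$ on $\mathbb R/\mathbb Z$ with a concentrated, positive, smooth kernel. This gives a smooth periodic function $\kappa$ with
$$0<\kappa\le e^c,\qquad \int_0^1\kappa=1,\qquad\int_0^1\kappa\log\kappa>c-1 .$$
Let $G$ be periodic with $G''=1-\kappa$. Let $\beta$ be a smooth function with values in $[0,1]$, supported in the interior of $\mathbb B$ and equal to $1$ on a slightly smaller ball $\mathbb B'$. For large $\omega$, consider the generating function
$$S(x',y,\theta)=x'y+s\,\omega^{-2}\beta(x',y,\theta)\,G\big(\omega(x'-y)\big).$$
With $\kappa$ evaluated at $\omega(x'-y)$, we have
$$\rho:=S_{x'y}=1-s\beta+s\beta\kappa+O(1/\omega),\qquad S_{yy},\ S_{x'x'}=s\beta(1-\kappa)+O(1/\omega).$$
For large $\omega$, we thus have $\rho>0$, and all three quantities have modulus at most $2e^c$.

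The maps $(x',y,\theta)\mapsto(S_y,y,\theta)$ and $(x',y,\theta)\mapsto(x',S_{x'},\theta)$ each change one coordinate monotonically, and both are the identity outside the support of $\beta$. They are therefore diffeomorphisms preserving $\mathbb B$, and both have Jacobian $\rho$. So the equations
$$x=S_y,\qquad y'=S_{x'}$$
define a volume-preserving diffeomorphism $\psi_s(x,y,\theta)=(x',y',\theta)$. Differentiating them at fixed $\theta$ shows that $T\psi_s$ has type $c$, with $p=S_{yy}$ and $q=S_{x'x'}$.

For $s=1$, a change of variables gives
$$\int_{\mathbb B}\log\rho\;dx\,dy\,d\theta=\int_{\mathbb B}\rho\log\rho\;dx'\,dy\,d\theta .$$
On $\mathbb B'$ we have $\rho=\kappa(\omega(x'-y))$. This part of the right side tends to $|\mathbb B'|\int_0^1\kappa\log\kappa$ as $\omega\to\infty$. Elsewhere $\rho\log\rho\ge-1$. Choose first $\mathbb B'$ close to $\mathbb B$, and then $\omega$ large. ∎

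### 3.2. Local

We next insert this perturbation at the start of an orbit segment.

**Proposition 3.3.** *Let $f$ be monotone for $Q$. Let $z\in X$, $n\ge1$ and $c>0$ satisfy $a_n(z),b_n(z)\ge c+2$. There is a foliation chart $\Phi$ with $\Phi(0)=z$ that has the following property. For all small $r>0$, the interior of the box $O=\Phi(r\mathbb B)$ supports an isotopy $\Psi_s$ from the identity such that:*

1. *$\Psi_s$ preserves $m$, each plaque, and a smooth area form along the plaques;*
2. *$T(f^n\circ\Psi_s)$ strictly increases $Q$ on nonzero vectors over $O$, for all $s\in[0,1]$;*
3. *the average of $\log\|T(f^n\circ\Psi_1)\|$ over $O$ is at most $a_n(z)-c+3+\log (C(z)C(f^nz))$.*

*Proof.* Write (1) as $Tf^n(z)E=E'\Lambda^2$, with $\Lambda$ as in Lemma 3.1. Take a foliation chart centered at $z$, and replace its first coordinate by a primitive of the density of $m$. Then precompose it with a linear map of $\mathbb R^2$. We obtain a chart $\Phi$ in which $m$ has constant density and $T\Phi(0)=E\Lambda^{-1}$.

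Define $\Psi_s(\Phi(rw))=\Phi(r\psi_s(w))$ for $w\in\mathbb B$, with $\psi_s$ from Lemma 3.2, and let $\Psi_s=\mathrm{id}$ elsewhere. The first property is clear.

As $r\to0$, the leafwise derivative of $f^n\circ\Psi_s$ at $\Phi(rw)$ converges, uniformly in $(s,w)\in[0,1]\times\mathbb B$, to
$$Tf^n(z)\;E\Lambda^{-1}\,T\psi_s(w)\,\Lambda E^{-1}=E'\,\big(\Lambda\,T\psi_s(w)\,\Lambda\big)\,E^{-1}.$$
The second property follows from Lemma 3.1 and compactness. The third follows from Lemmas 2.1, 3.1 and 3.2, since $1+\log3<3$. ∎

### 3.3. Global: proof of Theorem C

Write $\mu_\pm=\mu_\pm(f)$ and $C_0=\sup|\log\|Tf\||$. Choose $\sigma'$ and $\delta>0$ with
$$\sigma+(1+C_0)\delta<\sigma'<\min(\mu_+,-\mu_-).$$

*The tower.* Let $G_n$ be the set of points $z$ such that
$$a_n(z),\,b_n(z)\ge\sigma'n+2\qquad\text{and}\qquad a_n(z)+3+\log (C(z)C(f^nz))\le(\mu_++\delta)n .$$
By ergodicity and Lemma 2.1, $m(G_n)\to1$.

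The strong Rokhlin lemma [Sh] provides a tower of height $n+1$, of measure arbitrarily close to $1$, whose base is independent of $G_n$. So for some large $n$ there is a compact set $\Omega\subset G_n$ such that $\Omega,f\Omega,\dots,f^n\Omega$ are disjoint and $n\,m(\Omega)>1-\delta$. Fix an open set $W\supset\Omega$ such that $W,fW,\dots,f^nW$ are still disjoint.

Apply Proposition 3.3 with $c=\sigma'n$ at each point of $\Omega$. By Vitali's covering theorem, we can select finitely many disjoint boxes inside $W$ whose union $O$ satisfies $n\,m(O)>1-\delta$. Let $\Psi_s$ be the product of their isotopies, and put $g_s=f\circ\Psi_s$. On $W$ we have $g_s^j=f^j\circ\Psi_s$ for $1\le j\le n$.

*Monotonicity.* Let $\zeta:W\to[0,1]$ be continuous, compactly supported and equal to $1$ on $O$. For $z\in W$, $v\in T_z\mathcal F$ and $0\le j\le n$, set
$$Q_s(Tg_s^jv)=(1-\zeta(z))\,Q(Tg_s^jv)+\zeta(z)\Big[\Big(1-\frac jn\Big)Q(v)+\frac jn\,Q(Tg_s^nv)\Big].$$
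Put $Q_s=Q$ outside $\bigcup_{j=0}^nf^jW$. This field is continuous in $s$ and in the base point, and it equals $Q$ on $W\cup f^nW$.

For $v\ne0$, the right side is strictly increasing in $j$. If $z\in O$, this follows from the second property in Proposition 3.3. If $z\notin O$, it follows from the monotonicity of $f$.

In particular, the right side lies between the indefinite forms $Q(v)$ and $Q(Tg^n_sv)$. It therefore takes both signs, so $Q_s$ has signature $(1,1)$. At a point outside $\bigcup_{j=0}^{n-1}f^jW$, we have $g_s=f$, and $Q_s=Q$ at both the point and its image. Thus $g_s$ is monotone for $Q_s$.

*The exponents.* Cut each orbit of $g_1$ into blocks of length $n$ starting in $O$, and single steps outside $\mathcal T=\bigcup_{j=0}^{n-1}f^jO$. Submultiplicativity, Birkhoff's theorem and the third property in Proposition 3.3 give
$$\mu_+(g_1)\le\int_O\log\|Tg_1^n\|\,dm+\int_{X\setminus\mathcal T}\log\|Tf\|\,dm\le(\mu_+-\sigma'+\delta)\,n\,m(O)+C_0\delta .$$
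Since $n\,m(O)\le1$, the right side is less than $\mu_+-\sigma$. By Lemma 2.1, $\mu_+(g_s)$ is continuous in $s$. As $g_0=f$, there is $s$ with $\mu_+(g_s)=\mu_+-\sigma$.

Finally, $\Psi_s$ preserves an area form along the plaques, so $\log|\det T\Psi_s|$ is a bounded coboundary for $\Psi_s$. Hence
$$\mu_+(g_s)+\mu_-(g_s)=\int\log|\det Tg_s|\,dm=\mu_++\mu_- ,$$
and $\mu_-(g_s)=\mu_-+\sigma$. This proves Theorem C. ∎

## 4. Proof of the corollaries

### 4.1. The Bernoulli property

By Pesin [P], an ergodic smooth volume without zero exponents splits into finitely many cyclically permuted sets, on each of which the return map is Bernoulli. A K-automorphism is mixing, so for the map of Theorem B there is only one such set.

For the last assertion of Corollary 1, take $u$ entries equal to $h/u$ and $d-u$ entries equal to $-h/(d-u)$. Pesin's formula [P] says that the entropy is the sum of the positive exponents, which is $h$. ∎

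### 4.2. The identity component

The map $g$ of Section 2.6 is isotopic to $K_t$, and hence to $K_0$. We show that $K_0$ is isotopic to the identity.

The map $K_0$ is the identity outside $X$, and on $X$ it commutes with the fiber translations. By continuity, on all of $D\times\mathbb T^k$ it has the form
$$(q,\theta)\mapsto(F(q),\theta+c(q)). \tag{5}$$
One corner of $P$ corresponds to the end of $D$. Across the component of $N_i$ at that end, multiply the small displacements $F(q)-q$ and $c(q)$ by a fixed cutoff function of $q$, and use the identity beyond it. This gives maps $K^{(i)}$ of the form (5), with compact support in $D\times\mathbb T^k$.

If the numbers $\delta_i$ of Section 2.4 decrease fast enough, then $K^{(i)}\to K_0$ in the $C^1$ topology on $M$. For large $i$, the map $K^{(i)}$ is thus a diffeomorphism isotopic to $K_0$.

The group of compactly supported diffeomorphisms of $D$ is connected (Smale [Sm]). Compactly supported maps $D\to\mathbb T^k$ are homotopic to zero through such maps, because $\pi_2(\mathbb T^k)=0$. So $K^{(i)}$ is isotopic to the identity, and hence so is $f=g^N$.

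By Moser's theorem ([Mo], and [Ba] when there is boundary), the inclusion $\mathrm{Diff}^\infty_m(M)\subset\mathrm{Diff}^\infty(M)$ induces a bijection on components. This proves the first assertion of Corollary 2. For $d\ge3$, the zero list is realized in the identity component by [An]; see [BKR, §1.2]. This gives the second assertion. ∎
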